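\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\Mod{\mathrm{Mod}}
\def\Aut{\mathrm{Aut}}
\def\Ext{\mathrm{Ext}}
\def\C{\mathcal C}
\def\T{\mathcal T}
\def\OO{\mathcal O}
\def\DD{\mathbb D}
\def\CC{\mathbb C}

\title{Proper holomorphic maps of Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a connected orientable surface of finite type whose Teichm\"uller space $\T(S)$ has dimension at least two. We prove that every proper holomorphic self-map of $\T(S)$ is an automorphism, and hence a mapping class. More generally, the only proper holomorphic maps from $\T(S)$ onto normal complex spaces are the quotients by finite groups of automorphisms, and every finite correspondence between two such Teichm\"uller spaces is a union of graphs of biholomorphisms.
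\end{abstract}

\maketitle

\section{Introduction}

The Teichm\"uller space $\T(S)$ of a surface $S=S_{g,n}$ is a complex manifold of dimension $\xi(S)=3g-3+n$, on which the mapping class group $\Mod(S)$ acts by biholomorphisms. A theorem of Royden \cite{Royden} and Earle--Kra \cite{EK} says that $\T(S)$ has no other symmetries when $\xi(S)\ge2$. More precisely, every biholomorphism $\T(S)\to\T(S')$ is induced by a homeomorphism $S\to S'$, once $S_{1,2}$ and $S_{2,0}$ are replaced by $S_{0,5}$ and $S_{0,6}$, which have the same Teichm\"uller spaces. Ivanov \cite{Ivanov} showed how to deduce Royden's theorem from the simplicial rigidity of the curve complex $\C(S)$.

The rigidity of $\C(S)$ is known in two stronger forms. Shackleton \cite{Shackleton} proved that the map need not be assumed bijective, since local injectivity is enough. Aramayona and Leininger \cite{AL} proved that it need not be defined everywhere, by exhausting $\C(S)$ with finite rigid sets. It is natural to ask whether Royden's theorem can be strengthened in the same two ways. Some hypothesis is needed: $\T(S)$ is a bounded domain, so it has injective holomorphic self-maps with relatively compact image. The extensions known to us assume that the map is an isometric embedding \cite{BS} or an isometric submersion \cite{GG}, or that it descends to moduli space \cite{AAS}.

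In complex analysis the natural substitute for bijectivity is properness. Alexander \cite{Alexander} proved that proper holomorphic self-maps of the ball of dimension at least two are automorphisms. This was extended to classical bounded symmetric domains by Tumanov--Khenkin \cite{TK}, to maps from the ball onto other domains by Rudin \cite{Rudin}, and to multivalued maps by Bedford--Bell \cite{BB}. These results depend on the regularity of the boundary, which is not available for $\T(S)$. In this paper we show that their analogues nevertheless hold for Teichm\"uller space.

A {\em finite correspondence} between connected complex manifolds $M$ and $M'$ of the same dimension $\xi$ is a nonempty analytic subset $Z\subset M\times M'$, of pure dimension $\xi$, whose two projections are proper and have finite fibers.

\begin{theorem}\label{main}
Let $S$ and $S'$ be connected orientable surfaces of finite type with $\xi(S)=\xi(S')\ge 2$. Every finite correspondence between $\T(S)$ and $\T(S')$ is a finite union of graphs of biholomorphisms.
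\end{theorem}

\begin{remark}
No equivariance, metric condition or boundary regularity is assumed. The bound on $\xi$ is sharp, because a one-dimensional Teichm\"uller space is a disc, and finite Blaschke products are proper.
\end{remark}

The first consequence is the promised extension of Royden's theorem.

\begin{corollary}\label{C:alexander}
Suppose $\xi(S)\ge2$ and $\xi(S')\le\xi(S)$. Every proper holomorphic map $\T(S)\to\T(S')$ is a biholomorphism.
\end{corollary}

In fact, Theorem \ref{main} gives information about proper maps with an arbitrary target.

\begin{corollary}\label{C:rudin}
Suppose $\xi(S)\ge2$, and let $F$ be a proper holomorphic map from $\T(S)$ to a reduced complex space. Then there is a finite group $K<\Aut(\T(S))$ such that $F$ is the quotient map $\T(S)\to\T(S)/K$ followed by the normalization of the image of $F$.

In particular, if $S$ is closed of genus at least $4$, then every proper holomorphic map from $\T(S)$ onto a complex manifold is a biholomorphism.
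\end{corollary}

\begin{remark}
The last assertion fails in genus $3$, where a hyperelliptic involution fixes a hypersurface and so has a smooth quotient.
\end{remark}

Royden's theorem implies that $\T(S)$ is not homogeneous. This remains true up to finite branched coverings.

\begin{corollary}\label{C:homogeneous}
Suppose $\xi(S)\ge 2$. If there is a finite correspondence between $\T(S)$ and a complex manifold $M$, then every orbit of $\Aut(M)$ is countable. In particular, there is no proper holomorphic map, in either direction, between $\T(S)$ and a bounded symmetric domain of the same dimension.
\end{corollary}

We deduce Theorem \ref{main} from a local statement, in which small neighborhoods of points at infinity take the place of finite rigid sets. Fix a base point $o\in\T(S)$. The Teichm\"uller rays from $o$ are parametrized by a sphere $\Sigma$ of measured laminations. A {\em sector} with {\em base} $V$, where $V\subset\Sigma$ is an open cell, is the set of points that lie on rays with direction in $V$ and at distance more than some $R$ from $o$.

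\begin{theorem}\label{local}
Suppose $\xi(S)=\xi(S')\ge2$. Let $U\subset\T(S)$ be a sector with base $V$, and let $G\colon U\to\T(S')$ be an injective holomorphic map. Suppose that
\[ d\big(G(X_k),\,\T(S')\setminus G(U)\big)\to\infty \]
whenever $X_k\in U$ converges to a uniquely ergodic point of $V$. Then $G$ is the restriction of a biholomorphism $\T(S)\to\T(S')$.
\end{theorem}

The proof of Theorem \ref{local} combines the scaling method of several complex variables with the gluing principle of \cite{AL}, by which rigid pieces with enough overlap determine the same mapping class. The curve complex supplies the overlaps. To reduce Theorem \ref{main} to Theorem \ref{local} we adapt three further ideas: the transformation of the pluricomplex Green function under proper maps \cite{EZ,LS}, Shiga's use of radial limits in the Bers boundary \cite{Shiga}, and Miyachi's comparison of Gromov products with intersection numbers \cite{Miyachi14}.

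\medskip

\noindent{\bf Plan of the paper.} Section 2 fixes notation and states the results from the literature that we use. Theorem \ref{local} is proved in Section 3. In Section 4 we find a sector over which the sheets of a finite correspondence move away from each other. Section 5 contains the proofs of Theorem \ref{main} and its corollaries.

\section{Definitions}

Let $S$ and $S'$ satisfy $\xi(S)=\xi(S')=\xi\ge2$, and write $\T=\T(S)$ and $\T'=\T(S')$. We denote the Teichm\"uller distance by $d$ and its open balls by $B(X,R)$. These are relatively compact.

A {\em Teichm\"uller disc} is a holomorphic isometric embedding $f\colon\DD\to\T$, where the Poincar\'e metric is normalized so that $\tanh d(f(0),f(z))=|z|$. Any two points of $\T$ lie on such a disc. By \cite{Royden,EK}, $d$ is the Kobayashi distance. Thus holomorphic maps $\DD\to\T$ do not increase distances, and biholomorphisms are isometries. From the description of the automorphisms we need only the following.

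\begin{theorem}[\cite{Royden,EK}]\label{T:royden}
The group $\Aut(\T)$ acts properly discontinuously on $\T$. In particular, it is countable.
\end{theorem}

\begin{lemma}\label{L:schwarz}
Let $G_k\colon B(X_k,\rho_k)\to\T'$ be holomorphic, with $\rho_k\to\infty$. For every $R$ we have $d(G_k(P),G_k(Q))\le d(P,Q)+o(1)$, uniformly for $P,Q\in B(X_k,R)$.
\end{lemma}

\begin{proof}
Let $f$ be a Teichm\"uller disc through $Q$ with $f(0)=P$. Then $G_k\circ f$ is defined on the disc of radius $\tanh(\rho_k-R)$, and so
\[ \tanh d(G_k(P),G_k(Q))\le \frac{\tanh d(P,Q)}{\tanh(\rho_k-R)}.\qedhere \]
\end{proof}

\subsection{Directions}
We identify measured foliations with measured laminations, and write $i$ for intersection number and $\Ext_X$ for extremal length on $X$. Fix $o\in\T$, put $|X|=d(o,X)$, and let $\Sigma$ be the sphere of measured laminations $\lambda$ with $\Ext_o(\lambda)=1$.

For $X\ne o$, let $\mu(X)\in\Sigma$ be the lamination contracted along the geodesic from $o$ to $X$, so that
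\[ \Ext_X(\mu(X))=e^{-2|X|}. \]
By the theorems of Teichm\"uller and Hubbard--Masur \cite{HM}, the map $X\mapsto(|X|,\mu(X))$ is a homeomorphism from $\T\setminus\{o\}$ to $(0,\infty)\times\Sigma$. We use the same notation in $\T'$, with a base point $o'$.

We write $X_k\to\lambda$ if $|X_k|\to\infty$ and $\mu(X_k)\to\lambda$. A sector is a set of the form $\{X: |X|>R,\ \mu(X)\in V\}$, with $V$ an open cell; it is connected and simply connected. It is a sector {\em about} $\lambda$ if $\lambda\in V$.

We will use the inequalities of Kerckhoff \cite{Kerckhoff} and Minsky \cite{Minsky},
\[ \Ext_X(\nu)\le e^{2d(X,X')}\,\Ext_{X'}(\nu),\qquad i(\lambda,\nu)^2\le\Ext_X(\lambda)\,\Ext_X(\nu). \]
Taking $\lambda=\mu(X)$ and $\nu=\mu(X')$, we obtain
\begin{equation}\label{E:product}
i(\mu(X),\mu(X'))\le\exp\big(d(X,X')-|X|-|X'|\big).
\end{equation}

A lamination is {\em filling} if it is minimal and crosses every essential curve. If $\lambda$ is filling and $\nu\in\Sigma$, then $i(\lambda,\nu)=0$ if and only if $\nu$ has the same support as $\lambda$. We call $\lambda\in\Sigma$ {\em uniquely ergodic} if it is filling and no other point of $\Sigma$ has the same support.

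\begin{lemma}\label{L:deep}
Suppose $X_k\to\lambda$, with $\lambda$ uniquely ergodic. Then every sequence at bounded distance from $X_k$ also converges to $\lambda$. Consequently $d(X_k,\T\setminus U)\to\infty$ for every sector $U$ about $\lambda$.
\end{lemma}

\begin{proof}
If $d(X_k,X'_k)$ is bounded then $|X'_k|\to\infty$, and by \eqref{E:product} every accumulation point of $\mu(X_k')$ has zero intersection number with $\lambda$.
\end{proof}

Let $\OO=\Mod(S)\cdot o$. We call $\lambda\in\Sigma$ {\em typical} if it is uniquely ergodic and the ray from $o$ in the direction $\lambda$ returns to some bounded neighborhood of $\OO$ at arbitrarily large times.

If $f$ is a Teichm\"uller disc with $f(0)=o$, then the direction $\lambda_\theta=\mu(f(re^{i\theta}))$ is independent of $r$ and continuous in $\theta$. Every point of $\Sigma$ arises in this way for some $f$.

\begin{theorem}[\cite{KMS}]\label{T:KMS}
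For every such $f$, the direction $\lambda_\theta$ is typical for almost every $\theta$.
\end{theorem}

\subsection{The Bers boundary}
We use a Bers embedding to regard $\T'$ as a bounded domain in $\CC^\xi$, with Euclidean norm $\|\cdot\|$; see \cite{Bers}. Each $\psi\in\CC^\xi$ determines a representation $\rho_\psi\colon\pi_1(S')\to\mathrm{PSL}_2(\CC)$, and the functions $\psi\mapsto\operatorname{tr}^2\rho_\psi(a)$ are entire. For $\psi$ in the closure of $\T'$, the representation is discrete and faithful, and defines a hyperbolic $3$--manifold $M_\psi$.

Say that $\psi$ has {\em no accidental parabolics} if $\operatorname{tr}^2\rho_\psi(a)\ne4$ for every nontrivial nonperipheral $a$. This holds for all $\psi\in\T'$. Write $\ell_\psi(\nu)$ for the length in $M_\psi$ of the realizable part of a measured lamination $\nu$.

\begin{theorem}\label{T:bers}
With this notation:
\begin{enumerate}
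\item {\rm (Thurston, Bonahon \cite{Bonahon})} If $\psi\in\partial\T'$ has no accidental parabolics, then it has a filling ending lamination $E(\psi)$, and $\ell_\psi(\nu)=0$ only if $\nu$ is supported on $E(\psi)$.
\item {\rm (Brock--Canary--Minsky \cite{BCM})} Distinct such points $\psi$ have distinct ending laminations.
\item {\rm (Brock \cite{Brock})} The function $\ell_\psi(\nu)$ is jointly continuous in $\psi\in\overline{\T'}$ and $\nu$.
\item {\rm (Bers \cite{Bers})} For $Y\in\T'$, the length $\ell_Y(\nu)$ is at most twice the length of $\nu$ in the hyperbolic surface $Y$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{L:ending}
Suppose $Y_k\in\T'$ converges in $\CC^\xi$ to a point $\psi\in\partial\T'$ with no accidental parabolics. Then every accumulation point of $\mu(Y_k)$ has support $E(\psi)$.
\end{lemma}

\begin{proof}
The square of the hyperbolic length of $\nu$ on $Y$ is at most $2\pi|\chi(S')|\,\Ext_Y(\nu)$. Since $|Y_k|\to\infty$, part (4) gives $\ell_{Y_k}(\mu(Y_k))\to0$. Now apply (3) and (1).
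\end{proof}

We also need the classical theorems of Fatou and of F.~and M.~Riesz, in their local form.

\begin{theorem}\label{T:fatou}
Let $h$ be a bounded holomorphic function on $\DD$, or on a region $\{re^{i\theta}: r_0<r<1,\ \theta\in I\}$ with $I$ an open interval. Then $h$ has a radial limit at almost every $\theta$. If $h\not\equiv0$, then almost all of these limits are nonzero.
\end{theorem}

\subsection{Finite correspondences}
We recall some standard facts about analytic covers; see \cite[Chapter 1]{Chirka}. Let $Z\subset\T\times\T'$ be a finite correspondence. Its projection to $\T$ is a covering, of some degree $m\ge1$, away from a nowhere dense analytic subset of $\T$ called the {\em branch locus}. Counted with multiplicity, the fiber over $X$ is an unordered $m$--tuple
\[ Z(X)=\{Y_1,\ldots,Y_m\}\subset\T', \]
which varies continuously with $X$. Near a point where the $Y_j$ are distinct, $Z$ is the union of the graphs of $m$ holomorphic maps.

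If $h$ is an entire function on $(\CC^\xi)^m$ that is symmetric in its $m$ arguments, then $X\mapsto h(Y_1,\ldots,Y_m)$ is holomorphic on $\T$. It is also bounded, because $\T'$ is. We call it a {\em symmetric function} of $Z$.

Interchanging the two factors gives a finite correspondence $Z^{-1}$.

\begin{lemma}\label{L:compose}
If $Z_1\subset M\times M'$ and $Z_2\subset M'\times M''$ are finite correspondences, then so is
\[ Z_2\circ Z_1=\{(x,x''): (x,x')\in Z_1 \text{ and } (x',x'')\in Z_2\text{ for some }x'\}. \]
\end{lemma}

\begin{proof}
The set of triples $(x,x',x'')$ is the intersection of two analytic sets of pure dimension $2\xi$ in a manifold of dimension $3\xi$. It is nonempty, since the projections of $Z_1$ and $Z_2$ are onto, and its components have dimension at least $\xi$. Its projections to $M$ and to $M''$ are proper with finite fibers, so it has pure dimension $\xi$. By Remmert's proper mapping theorem, its image in $M\times M''$ is analytic, of pure dimension $\xi$.
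\end{proof}

\section{Rigid sectors}

In this section we prove Theorem \ref{local}. We will show that $G$ is close to some biholomorphism near each point of $\OO$ that lies far out in the sector, and that nearby points of $\OO$ give the same biholomorphism. To make use of this, we need to know that $\OO$ is coarsely connected near a point at infinity. A {\em $D$--chain} is a finite sequence of points in which consecutive points are at distance at most $D$.

\begin{lemma}\label{L:chains}
There is $D\ge1$ with the following property. If $\lambda$ is uniquely ergodic and $U_1$ is a sector about $\lambda$, then there is a sector $U_0\subset U_1$ about $\lambda$ such that any two points of $\OO\cap U_0$ are joined by a $D$--chain in $\OO\cap U_1$.
\end{lemma}

\begin{proof}
Let $a_1,\ldots,a_r$ represent the $\Mod(S)$--orbits of vertices of $\C(S)$. For a curve $c$ put
\[ \OO_c=\{\gamma o : \gamma\in\Mod(S),\ \gamma^{-1}(c)\in\{a_1,\ldots,a_r\}\}. \]
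These sets cover $\OO$, and $\gamma\OO_c=\OO_{\gamma c}$. Each is a translate of the orbit of $o$ under the stabilizer of some $a_j$. These stabilizers are finitely generated, and $\C(S)$ has finitely many orbits of edges. We may therefore choose $D$ so that any two points of $\OO_c$ are joined by a $D$--chain in $\OO_c$, and so that $d(\OO_b,\OO_c)<D$ whenever $b$ and $c$ are disjoint.

Recall that $\C(S)$ is hyperbolic \cite{MM}. By Klarreich's theorem \cite{Klarreich}, its Gromov boundary is the space of supports of filling measured laminations, and a sequence of curves converges to such a point exactly when all of its projective accumulation points have that support. Thus $c_k$ converges to the support of $\lambda$ in $\C(S)\cup\partial\C(S)$ if and only if $\hat c_k\to\lambda$ in $\Sigma$, where $\hat c=c/\sqrt{\Ext_o(c)}$.

We claim that for $X_k\in\OO_{c_k}$,
\begin{equation}\label{E:converge}
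X_k\to\lambda\quad\text{if and only if}\quad \hat c_k\to\lambda.
\end{equation}
Indeed, $\Ext_{X_k}(c_k)\le L$, where $L=\max_j\Ext_o(a_j)$. Hence
\[ \Ext_o(c_k)\le Le^{2|X_k|}\qquad\text{and}\qquad i(\hat c_k,\mu(X_k))^2\le \frac{L\,e^{-2|X_k|}}{\Ext_o(c_k)}. \]
If $\hat c_k\to\lambda$ then $\Ext_o(c_k)\to\infty$, since $\lambda$ is not a curve. So either side of \eqref{E:converge} implies $|X_k|\to\infty$. As the extremal lengths of curves on $o$ are bounded below, we then have $i(\hat c_k,\mu(X_k))\to0$. The claim follows from the unique ergodicity of $\lambda$.

If the lemma were false, there would be sequences $X_k,X_k'\to\lambda$ in $\OO$ such that every $D$--chain in $\OO$ from $X_k$ to $X_k'$ leaves $U_1$. Choose curves with $X_k\in\OO_{c_k}$ and $X_k'\in\OO_{c_k'}$, and a geodesic from $c_k$ to $c_k'$ in $\C(S)$. By the choice of $D$, there is a $D$--chain from $X_k$ to $X'_k$ in the union of the sets $\OO_b$, with $b$ on this geodesic. It contains a point $X_k''\notin U_1$, say $X_k''\in\OO_{b_k}$.

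By \eqref{E:converge}, $c_k$ and $c'_k$ converge to the same point of $\partial\C(S)$. By hyperbolicity, so does $b_k$. Then \eqref{E:converge} gives $X_k''\to\lambda$, a contradiction.
\end{proof}

Fix this $D$. A nontrivial automorphism of $\T$ cannot be the identity on $B(o,D)$, and by Theorem \ref{T:royden} only finitely many automorphisms move $o$ by at most $1$. So there is $\delta>0$ such that every nontrivial automorphism moves some point of $B(o,D)$ by more than $2\delta$. Conjugating, the same is true of $B(X,D)$ for every $X\in\OO$.

For the rest of the section, $U$, $V$ and $G$ are as in Theorem \ref{local}.

\begin{definition}[Label]
Let $X\in\OO$, with $B(X,D)\subset U$. A biholomorphism $\phi\colon\T\to\T'$ is a {\em label} of $X$ if $d(G(P),\phi(P))\le\delta$ for all $P\in B(X,D)$.
\end{definition}

By the choice of $\delta$, a point has at most one label.

\begin{lemma}\label{L:labels}
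Suppose $X_k\in\OO$ converges to a uniquely ergodic point of $V$. Then $X_k$ has a label $\phi_k$ for all large $k$, and for every $R$,
\begin{equation}\label{E:close}
\sup_{P\in B(X_k,R)}d(G(P),\phi_k(P))\to0.
\end{equation}
\end{lemma}

\begin{proof}
Since labels are unique, it suffices to show that every subsequence has a further subsequence for which there are biholomorphisms $\phi_k$ satisfying \eqref{E:close}. We therefore pass to subsequences freely.

Write $X_k=\gamma_k o$ and $Y_k=G(X_k)$. The map $G$ is a biholomorphism onto its open image; let $H$ be its inverse. By Lemma \ref{L:deep} and the hypothesis on $G$, the maps $G$ and $H$ are defined on balls about $X_k$ and $Y_k$ whose radii tend to infinity. We apply Lemma \ref{L:schwarz} to both. It follows that, for every $R$, the restrictions of $G$ to $B(X_k,R)$ and of $H$ to $B(Y_k,R)$ change distances by $o(1)$.

We first show that the $Y_k$ project to a relatively compact subset of the moduli space of $S'$. Otherwise, by Mumford's compactness criterion, we may assume that $Y_k$ contains an essential annulus whose modulus tends to infinity. The Dehn twist $\tau_k$ about its core then satisfies $d(Y_k,\tau_kY_k)\to0$.

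Fix $s>0$. As a function of $j\ge0$, the distance $d(Y_k,\tau_k^jY_k)$ starts at zero, is unbounded, and has increments at most $d(Y_k,\tau_kY_k)$. So we may choose $j_k$ with $d(Y_k,\tau_k^{j_k}Y_k)\to s$. Consider the holomorphic maps
\[ A_k^{\pm}=\gamma_k^{-1}\circ H\circ\tau_k^{\pm j_k}\circ G\circ\gamma_k. \]
On any given ball about $o$, and for large $k$, they are defined, they are inverse to one another, and they change distances by $o(1)$. Moreover $d(o,A_k^\pm(o))\to s$. By Montel's theorem they subconverge to mutually inverse holomorphic self-maps of $\T$. We obtain an automorphism of $\T$ that moves $o$ by exactly $s$. Since $s$ was arbitrary, $\Aut(\T)$ is uncountable, contradicting Theorem \ref{T:royden}.

We may thus choose $\gamma_k'\in\Mod(S')$ so that the points $(\gamma'_k)^{-1}Y_k$ are bounded. By Montel's theorem again, the maps
\[ (\gamma'_k)^{-1}\circ G\circ\gamma_k\qquad\text{and}\qquad\gamma_k^{-1}\circ H\circ\gamma_k' \]
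subconverge, uniformly on compact sets, to a biholomorphism $\phi\colon\T\to\T'$ and its inverse. Then $\phi_k=\gamma_k'\circ\phi\circ\gamma_k^{-1}$ satisfies \eqref{E:close}.
\end{proof}

We can now prove the local rigidity theorem.

\begin{proof}[Proof of Theorem \ref{local}]
By Theorem \ref{T:KMS} there is a typical $\lambda\in V$. Apply Lemma \ref{L:labels}, with $R=2D$, to sequences converging to $\lambda$. It shows that there is a sector $U_1\subset U$ about $\lambda$ such that every $X\in\OO\cap U_1$ has a label, and this label is within $\delta$ of $G$ on all of $B(X,2D)$. Hence two points of $\OO\cap U_1$ at distance at most $D$ have the same label.

Let $U_0$ be the sector given by Lemma \ref{L:chains}, and let $V_0$ be its base. The set $\OO\cap U_0$ is nonempty, by Lemma \ref{L:deep} and because $\lambda$ is typical. All of its points have the same label, which we call $\phi$.

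Let $\nu\in V_0$ be typical. There are points $P_k$ tending to infinity along the ray in the direction $\nu$, and points $X_k\in\OO$ with $d(P_k,X_k)$ bounded. By Lemma \ref{L:deep} we have $X_k\to\nu$, so $X_k$ lies in $U_0$, and has label $\phi$, for large $k$. Lemma \ref{L:labels} now gives $d(G(P_k),\phi(P_k))\to0$. Since $\T'$ is a bounded domain and $d$ is its Kobayashi distance, it follows that
\begin{equation}\label{E:euclid}
\|G(P_k)-\phi(P_k)\|\to0.
\end{equation}

Finally, let $P\in U_0$, and let $f$ be the Teichm\"uller disc through $P$ with $f(0)=o$. Then $f^{-1}(P)$ lies in a region $\{re^{i\theta}: r_0<r<1,\ \theta\in I\}$ that $f$ maps into $U_0$. On this region the coordinates of $G\circ f-\phi\circ f$ are bounded holomorphic functions. By Theorem \ref{T:KMS} and \eqref{E:euclid}, their radial limits vanish almost everywhere. So they vanish identically, by Theorem \ref{T:fatou}. Thus $G=\phi$ on $U_0$, and therefore on the connected set $U$.
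\end{proof}

\section{Separating the sheets}

Throughout this section $Z\subset\T\times\T'$ is a finite correspondence, of degree $m$ over $\T$. Our goal is to find a sector over which the $m$ points of $Z(X)$ lie in definitely different directions. The first step is a Schwarz lemma for $Z$, which rests on the following theorem of Krushkal \cite{Krushkal}; see \cite{Miyachi19} for another proof.

\begin{theorem}\label{T:green}
For every $Y\in\T'$, the function $\log\tanh d(Y,\cdot)$ is plurisubharmonic on $\T'$.
\end{theorem}

\begin{lemma}\label{L:green}
Let $(X,Y)\in Z$ and $X'\in\T$, and write $Z(X')=\{Y_1,\ldots,Y_m\}$. Then
\[ \prod_{j=1}^m\tanh d(Y,Y_j)\le\tanh d(X,X'). \]
\end{lemma}

\begin{proof}
Let $u(X')$ be the logarithm of the left-hand side. It is a continuous function $\T\to[-\infty,0)$. By Theorem \ref{T:green} it is plurisubharmonic off the branch locus, and so everywhere. Let $f$ be a Teichm\"uller disc with $f(0)=X$, and write $Z(f(z))=\{Y_1(z),\ldots,Y_m(z)\}$. We must show that $u(f(z))\le\log|z|$.

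If $\T'$ contains the Euclidean ball of radius $\epsilon$ about $Y$, then $\tanh d(Y,Y')\le\|Y'-Y\|/\epsilon$ for all $Y'\in\T'$. Also, by homogeneity and compactness, there is a constant $C_1$ such that
\[ \prod_{j=1}^m\|v_j\|\le C_1\max_{\|p\|=1}\Big|\prod_{j=1}^m p(v_j)\Big|\qquad\text{for all }v_1,\ldots,v_m\in\CC^\xi, \]
where $p$ ranges over linear functionals.

For $\|p\|=1$, the function $\prod_jp(Y_j(z)-Y)$ is holomorphic on $\DD$ and bounded independently of $p$. It vanishes at $0$, because $Y\in Z(X)$. So it is at most $C_2|z|$ in absolute value, with $C_2$ independent of $p$.

Together these estimates show that $u(f(z))-\log|z|$ is bounded above near $0$. This function is subharmonic on $\DD\setminus\{0\}$, and its upper limit at $\partial\DD$ is at most $0$. The maximum principle completes the proof.
\end{proof}

\begin{corollary}\label{C:lift}
There is a constant $C$ such that, for all $(X,Y)\in Z$:
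\begin{enumerate}
\item for every $X'\in\T$ there is $Y'\in Z(X')$ with $d(Y,Y')\le d(X,X')+C$;
\item for every $Y'\in\T'$ there is $X'\in Z^{-1}(Y')$ with $d(X,X')\le d(Y,Y')+C$;
\item $\big||X|-|Y|\big|\le C$.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $r=\tanh d(X,X')$. By Lemma \ref{L:green}, some $Y'\in Z(X')$ has $\tanh d(Y,Y')\le r^{1/m}$. Since $1-r^{1/m}\ge(1-r)/m$, we get
\[ e^{2d(Y,Y')}\le\frac{2m}{1-r}\le 2m\,e^{2d(X,X')}. \]
This proves (1), and (2) is the same statement for $Z^{-1}$. For (3), take $X'=o$ in (1) and $Y'=o'$ in (2), and enlarge $C$, using that $Z(o)$ and $Z^{-1}(o')$ are finite sets.
\end{proof}

We will separate the sheets along a single ray by means of the Bers boundary. Corollary \ref{C:lift} then spreads the separation to a whole sector.

\begin{proposition}\label{P:separate}
Suppose that $Z(o)$ consists of $m$ distinct points, and let $f$ be a Teichm\"uller disc with $f(0)=o$. For almost every $\theta$ there are a sector $U$ about $\lambda_\theta$ and a constant $c>0$ with the following property. If $X\in U$ and $Z(X)=\{Y_1,\ldots,Y_m\}$, then
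\[ i(\mu(Y_j),\mu(Y_l))\ge c\qquad\text{for all }j\ne l. \]
\end{proposition}

\begin{proof}
{\bf Step 1: along a ray.} Finitely many symmetric polynomials embed the space of unordered $m$--tuples in the compact set $\overline{\T'}$ into a Euclidean space. Applying Theorem \ref{T:fatou} to them, we see that for almost every $\theta$ the tuple $Z(f(re^{i\theta}))$ converges as $r\to1$. The limit $\{\psi_1,\ldots,\psi_m\}$ lies in $\partial\T'$, by Corollary \ref{C:lift}(3).

Choose a linear functional $p$ that is injective on $Z(o)$. Consider the countably many symmetric functions
\[ \prod_{j\ne l}p(Y_j-Y_l)\qquad\text{and}\qquad\prod_j\big(\operatorname{tr}^2\rho_{Y_j}(a)-4\big), \]
where $a\in\pi_1(S')$ is nontrivial and nonperipheral. None of them vanishes at $o$. By Theorem \ref{T:fatou}, for almost every $\theta$ their compositions with $f$ all have nonzero radial limits.

Fix such a $\theta$. Then the $\psi_j$ are distinct and have no accidental parabolics. By Theorem \ref{T:bers}, the laminations $E(\psi_1),\ldots,E(\psi_m)$ are filling and distinct. Let $\lambda=\lambda_\theta$, and let $P(t)$ be the unit speed ray from $o$ in the direction $\lambda$. For large $t$, number the points of $Z(P(t))$ so that $Y_j(t)\to\psi_j$.

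\smallskip

\noindent{\bf Step 2: in a sector.} If the conclusion fails for this $\theta$, there is a sequence $X_k\to\lambda$, with $Z(X_k)=\{Y^1_k,\ldots,Y_k^m\}$, such that $i(\mu(Y_k^1),\mu(Y_k^2))\to0$. After passing to a subsequence, $\mu(Y_k^l)$ converges to some $\nu_l$ for each $l$, and $i(\nu_1,\nu_2)=0$.

Fix $j$ and a large $t$. Since $\mu(X_k)\to\lambda$, the point at distance $t$ from $o$ on the geodesic to $X_k$ converges to $P(t)$. Thus $d(P(t),X_k)\le|X_k|-t+1$ for large $k$. By Corollary \ref{C:lift}(1), for each large $k$ there is an index $l$ with
\[ d(Y_j(t),Y_k^l)\le|X_k|-t+1+C. \]
By Corollary \ref{C:lift}(3), we have $|Y_j(t)|\ge t-C$ and $|Y_k^l|\ge|X_k|-C$. So \eqref{E:product} gives
\[ i\big(\mu(Y_j(t)),\mu(Y_k^l)\big)\le e^{3C+1-2t}. \]
Some index $l$ occurs for infinitely many $k$, and for this index $i(\mu(Y_j(t)),\nu_l)\le e^{3C+1-2t}$.

Now let $t\to\infty$ along a sequence for which this index is a constant $l(j)$ and $\mu(Y_j(t))$ converges. By Lemma \ref{L:ending} the limit has support $E(\psi_j)$, and it has zero intersection number with $\nu_{l(j)}$. Hence $\nu_{l(j)}$ has support $E(\psi_j)$.

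As the $E(\psi_j)$ are distinct, $j\mapsto l(j)$ is injective, and so is a permutation of $\{1,\ldots,m\}$. Therefore $\nu_1$ and $\nu_2$ are filling laminations with different supports. This contradicts $i(\nu_1,\nu_2)=0$.
\end{proof}

\section{Correspondences and proper maps}

We are now ready to prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Each irreducible component of a finite correspondence is again a finite correspondence, and contributes at least $1$ to the degree. So we may assume that $Z$ is irreducible.

By Lemma \ref{L:compose}, $W=Z^{-1}\circ Z$ is a finite correspondence between $\T$ and itself. We have $X'\in W(X)$ exactly when $Z(X)$ and $Z(X')$ have a point in common. In particular $X\in W(X)$.

Choose the base point $o$ outside the branch loci of $Z$ and $W$. Apply Proposition \ref{P:separate} to both correspondences, with the same disc $f$, and with $o$ as the base point in both factors for $W$. We obtain a sector $U$ about some $\lambda$, with base $V$, and a constant $c>0$, that work for $Z$ and for $W$. Since $i(\lambda,\lambda)=0$, we may shrink $V$ so that $i(\nu,\nu')<c$ for all $\nu,\nu'\in V$.

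Over $U$ the points of $Z(X)$ are distinct, and $U$ is simply connected. So $Z$ contains the graph of a holomorphic map $G\colon U\to\T'$. We check that $G$ satisfies the hypotheses of Theorem \ref{local}.

Suppose $X,X'\in U$ and $G(X)=G(X')$. Then $X$ and $X'$ both belong to $W(X)$, while $i(\mu(X),\mu(X'))<c$. Hence $X=X'$, and $G$ is injective.

Next, let $X_k\in U$ converge to a uniquely ergodic point of $V$. Fix $R$, and let $Y_k\in B(G(X_k),R)$ be arbitrary. We must show that $Y_k\in G(U)$ for large $k$. By Corollary \ref{C:lift}(2), there is $X'_k$ with
\[ Y_k\in Z(X_k')\qquad\text{and}\qquad d(X_k,X_k')\le R+C. \]
By Lemma \ref{L:deep}, $X_k'\in U$ for large $k$, and Lemma \ref{L:schwarz} applies to $G$ near $X_k$. It gives
\[ d(Y_k,G(X_k'))\le 2R+C+o(1). \]
On the other hand, by \eqref{E:product} and Corollary \ref{C:lift}(3), distinct points of $Z(X_k')$ are at distance at least $2|X'_k|-2C+\log c$, which tends to infinity. Thus $Y_k=G(X_k')$ for large $k$, as required.

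By Theorem \ref{local}, $G$ extends to a biholomorphism $\phi\colon\T\to\T'$. The graph of $\phi$ and $Z$ are irreducible analytic sets of dimension $\xi$ whose intersection has dimension $\xi$. So they are equal.
\end{proof}

It remains to deduce the corollaries. A compact analytic subset of a bounded domain is finite, so a proper holomorphic map defined on a bounded domain has finite fibers.

\begin{proof}[Proof of Corollary \ref{C:alexander}]
Since the fibers are finite, $\xi(S')=\xi(S)$. The graph of the map is then an irreducible finite correspondence, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:rudin}]
Let $K=\{\gamma\in\Aut(\T): F\circ\gamma=F\}$. This group preserves the finite set $F^{-1}(F(o))$, so it is finite by Theorem \ref{T:royden}.

Consider the analytic set
\[ Z=\{(X,X')\in\T\times\T: F(X)=F(X')\}. \]
Its projections are proper with finite fibers, so its components have dimension at most $\xi$. By Theorem \ref{main}, each component of dimension $\xi$ is the graph of an automorphism, which must lie in $K$. The remaining components project onto an analytic set $A\subset\T$ of dimension less than $\xi$.

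It follows that every fiber of $F$ over $F(\T)\setminus F(A)$ is a single $K$--orbit. So the induced map $\T/K\to F(\T)$ is finite and surjective, and is one-to-one over the complement of a nowhere dense analytic set. Since $\T/K$ is normal, this map is the normalization of $F(\T)$.

Suppose now that $S$ is closed of genus $g\ge4$ and that $F$ maps onto a manifold. Then $F$ is the quotient map by $K$. The zero set of its Jacobian is thus the union of the fixed sets of the nontrivial elements of $K$, and it is either empty or a hypersurface. By the Riemann--Hurwitz formula, the fixed set of a nontrivial mapping class has dimension at most $2g-1$, and hence codimension at least $g-2\ge2$. So $K$ acts freely. A nontrivial finite group cannot act freely on a contractible manifold, so $K$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:homogeneous}]
Let $Z\subset\T\times M$ be a finite correspondence. Given $y\in M$, choose $X$ with $(X,y)\in Z$. Given $\alpha\in\Aut(M)$, choose $X'$ with $(X',\alpha(y))\in Z$. Then $(X,X')$ lies in $Z^{-1}\circ\alpha\circ Z$, which is a finite correspondence by Lemma \ref{L:compose}. Theorem \ref{main} shows that $X'\in\Aut(\T)\cdot X$.

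The orbit of $y$ is therefore contained in the union of the finite fibers of $Z$ over the countable set $\Aut(\T)\cdot X$. For the last assertion, observe that a bounded symmetric domain is homogeneous, and that the graph of a proper holomorphic map between bounded domains of the same dimension is a finite correspondence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alexander} H.~Alexander, {\em Proper holomorphic mappings in $\CC^n$}, Indiana Univ. Math. J. 26 (1977).

\bibitem{AAS} S.~Antonakoudis, J.~Aramayona and J.~Souto, {\em Holomorphic maps between moduli spaces}, Ann. Inst. Fourier 68 (2018).

\bibitem{AL} J.~Aramayona and C.~J. Leininger, {\em Exhausting curve complexes by finite rigid sets}, Pacific J. Math. 282 (2016).

\bibitem{BB} E.~Bedford and S.~Bell, {\em Boundary behavior of proper holomorphic correspondences}, Math. Ann. 272 (1985).

\bibitem{BS} F.~Benirschke and C.~A. Serv\'an, {\em Isometric embeddings of Teichm\"uller spaces are covering constructions}, arXiv:2305.04153.

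\bibitem{Bers} L.~Bers, {\em On boundaries of Teichm\"uller spaces and on Kleinian groups, I}, Ann. of Math. 91 (1970).

\bibitem{Bonahon} F.~Bonahon, {\em Bouts des vari\'et\'es hyperboliques de dimension $3$}, Ann. of Math. 124 (1986).

\bibitem{Brock} J.~Brock, {\em Continuity of Thurston's length function}, Geom. Funct. Anal. 10 (2000).

\bibitem{BCM} J.~Brock, R.~Canary and Y.~Minsky, {\em The classification of Kleinian surface groups, II: the ending lamination conjecture}, Ann. of Math. 176 (2012).

\bibitem{Chirka} E.~M. Chirka, {\em Complex analytic sets}, Kluwer, 1989.

\bibitem{EK} C.~J. Earle and I.~Kra, {\em On isometries between Teichm\"uller spaces}, Duke Math. J. 41 (1974).

\bibitem{EZ} A.~Edigarian and W.~Zwonek, {\em Invariance of the pluricomplex Green function under proper mappings with applications}, Complex Variables Theory Appl. 35 (1998).

\bibitem{GG} D.~Gekhtman and M.~Greenfield, {\em Isometric submersions of Teichm\"uller spaces are forgetful}, Israel J. Math. 247 (2022).

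\bibitem{HM} J.~Hubbard and H.~Masur, {\em Quadratic differentials and foliations}, Acta Math. 142 (1979).

\bibitem{Ivanov} N.~V. Ivanov, {\em Automorphisms of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices (1997).

\bibitem{Kerckhoff} S.~Kerckhoff, {\em The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).

\bibitem{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie, {\em Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem{Klarreich} E.~Klarreich, {\em The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. 16 (2022).

\bibitem{Krushkal} S.~L. Krushkal, {\em The Green function of Teichm\"uller spaces with applications}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{LS} F.~L\'arusson and R.~Sigurdsson, {\em Plurisubharmonic functions and analytic discs on manifolds}, J. Reine Angew. Math. 501 (1998).

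\bibitem{MM} H.~Masur and Y.~Minsky, {\em Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).

\bibitem{Minsky} Y.~Minsky, {\em Teichm\"uller geodesics and ends of hyperbolic $3$-manifolds}, Topology 32 (1993).

\bibitem{Miyachi14} H.~Miyachi, {\em Unification of extremal length geometry on Teichm\"uller space via intersection number}, Math. Z. 278 (2014).

\bibitem{Miyachi19} H.~Miyachi, {\em Pluripotential theory on Teichm\"uller space I: pluricomplex Green function}, Conform. Geom. Dyn. 23 (2019).

\bibitem{Royden} H.~L. Royden, {\em Automorphisms and isometries of Teichm\"uller space}, in Advances in the theory of Riemann surfaces, Ann. of Math. Studies 66 (1971).

\bibitem{Rudin} W.~Rudin, {\em Proper holomorphic maps and finite reflection groups}, Indiana Univ. Math. J. 31 (1982).

\bibitem{Shackleton} K.~J. Shackleton, {\em Combinatorial rigidity in curve complexes and mapping class groups}, Pacific J. Math. 230 (2007).

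\bibitem{Shiga} H.~Shiga, {\em On analytic and geometric properties of Teichm\"uller spaces}, J. Math. Kyoto Univ. 24 (1984).

\bibitem{TK} A.~E. Tumanov and G.~M. Khenkin, {\em Local characterization of analytic automorphisms of classical domains}, Dokl. Akad. Nauk SSSR 267 (1982).

\end{thebibliography}

\end{document}
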